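\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{thmcqy}{Theorem (Chang, Qing, Yang; [CQY07a])}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diver}{div}

\begin{document}

\title{A gap theorem for the total $Q$-curvature in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact four-manifold with positive Yamabe constant is
diffeomorphic to the sphere as soon as its total $Q$-curvature is close enough
to $16\pi^2$. This answers a question of Chang, Qing and Yang. For Einstein
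metrics the gap is explicit: if $\Ric=3g$ and $g$ is not the round metric of
$\mS^4$, its volume is less than $15/16$ of that of the sphere. Both proofs rest
on the Green's function argument used by Humbert and Raulot \cite{HR} for the
mass of the Paneitz-Branson operator.
\end{abstract}

\maketitle

\section{Introduction}

Consider a compact connected Riemannian four-manifold $(M,g)$ without boundary.
We write $S_g$ for its scalar curvature, $E_g:=\Ric_g-\frac14S_g\,g$ for its
trace-free Ricci tensor and $W_g$ for its Weyl tensor. Our conventions are
$\Delta=\diver\nabla$ and $|W|^2=\frac14W_{ijkl}W^{ijkl}$. The $Q$-curvature and
the {\it total $Q$-curvature} of $g$ are
$$Q_g:=-\frac16\Delta S_g+\frac1{24}S_g^2-\frac12|E_g|^2,\qquad
\kappa(g):=\int_MQ_g\,dv_g .$$
The Chern-Gauss-Bonnet formula
\begin{equation}\label{cgb}
8\pi^2\chi(M)=\kappa(g)+\int_M|W_g|^2dv_g
\end{equation}
shows that $\kappa$ is a conformal invariant, equal to $16\pi^2$ on the round
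sphere $\mS^4$. A second conformal invariant is the Yamabe constant
$$Y(g):=\inf_{u\not\equiv0}\ \|u\|_{L^4}^{-2}\int_M\big(6|\nabla u|^2+S_gu^2\big)dv_g .$$
Our only standing assumption is \\

\noindent{\bf (a)} $Y(g)>0$. \\

\noindent Gursky \cite{Gu99} showed that {\bf (a)} implies
$\kappa(g)\leq16\pi^2$, and that equality characterizes the conformal class of
the round sphere. Chang, Qing and Yang (\cite[\S1]{CQY07a}, \cite[\S1]{CQY07b})
asked whether $M$ has to be diffeomorphic to $\mS^4$ when $\kappa(g)$ is merely
close to $16\pi^2$. The same statement for $Y$ is false, since long products
$\mS^1\times\mS^3$ have Yamabe constant arbitrarily close to that of $\mS^4$. We
answer their question affirmatively.

\begin{theorem}\label{main}
There is a universal constant $\ep>0$ such that if $(M,g)$ satisfies {\bf (a)} and
$$\kappa(g)>16\pi^2-\ep,$$
then $M$ is diffeomorphic to $\mS^4$. In particular,
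$\int_M|W_g|^2dv_g=16\pi^2-\kappa(g)<\ep$.
\end{theorem}

\noindent Our proof gives no value for $\ep$. For Einstein metrics, we show that
$\ep=\pi^2$ works. Note that $\kappa(g)=6\vol(M,g)$ when $\Ric_g=3g$.

\begin{theorem}\label{einstein}
Assume that $\Ric_g=3g$ and that $(M,g)$ is not isometric to $\mS^4$. Then
$$\vol(M,g)<\frac{15}{16}\vol(\mS^4),\qquad\text{that is,}\qquad\kappa(g)<15\pi^2 .$$
\end{theorem}

\noindent The sphere theorem of Chang, Gursky and Yang \cite{CGY} states that $M$
is diffeomorphic to $\mS^4$ or $\mR P^4$ if {\bf (a)} holds and
$\int_M|W_g|^2dv_g<\kappa(g)$. By \eqref{cgb}, it contains Theorem \ref{main} in
the case $\chi(M)=2$. What has to be overcome in general is that nothing is
assumed on $\chi(M)$, so that the Weyl energy could a priori be arbitrarily large.
As for Theorem \ref{einstein}, the existence of some volume gap follows from
compactness arguments \cite{An90}, and Gursky \cite{Gu00} obtained the constant
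$1/3$ for Einstein metrics on the manifold $\mS^4$. We know of no earlier
numerical gap of comparable size which is valid for all topological types. \\

\noindent The idea behind both proofs is taken from Humbert and Raulot \cite{HR}.
In dimension $n\geq5$, they blow up the metric with the Green's function of the
Yamabe operator. The new metric is scalar flat, its $Q$-curvature is a negative
multiple of $|E|^2$, and the mass of the Paneitz-Branson operator becomes the
integral of a square. In dimension four the role of the mass is played by
$16\pi^2-\kappa(g)$. This is Formula \eqref{key} below, which was observed by
Hang and Yang \cite{HY}. We exploit the fact that this number {\it does not depend
on the pole} of the Green's function. Placing the pole where the curvature is
largest, we find that a definite amount of it is spent nearby, however small the
scale of the curvature may be.

This needs some regularity at the scale of the curvature. Einstein metrics have
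it, and in the general case we create it with the Ricci flow. Smoothing theorems
such as \cite{CCL,LL} require the full curvature to be locally small in $L^2$,
whereas we only control $E_g$. We recover the missing information from a localized
Chern-Gauss-Bonnet formula, a device used for Einstein metrics by Cheeger and Tian
\cite{CT}. Related recent works are those of Gursky and Malchiodi \cite{GM}, on the
Green's function of Einstein four-manifolds, and of Lai \cite{La}, where a blow-up
argument along the $L^2$ curvature flow is used on homology spheres. \\

\noindent The partial answer given by Chang, Qing and Yang to their question
concerns Bach flat metrics, i.e.\ the critical points of the Weyl energy:

\begin{thmcqy}
For every $\Lambda_0>0$ there is $\ep_0>0$ with the following property. If $g$ is
Bach flat and satisfies {\bf (a)}, $\int_M|W_g|^2dv_g\leq\Lambda_0$ and
$\kappa(g)>16\pi^2-\ep_0$, then $(M,g)$ is conformally equivalent to $\mS^4$.
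\end{thmcqy}

\noindent By the last assertion of Theorem \ref{main}, the bound on the Weyl energy
can now be deleted from this statement, and $\ep_0$ can be taken universal.

\section{Proof of Theorem \ref{main}}\label{proof1}

Throughout this section, $C$ and $c$ denote positive universal constants and
$\|\cdot\|$ is the $L^2$ norm on $M$. We set $Y_0:=Y(\mS^4)$, so that
$Y_0^2=384\pi^2$. By the solution of the Yamabe problem (see \cite{LP}),
$Y(g)\leq Y_0$, and under {\bf (a)} there is a metric $\tilde g$ conformal to $g$
with $S_{\tilde g}=12$ and $Y(g)=12\vol(M,\tilde g)^{1/2}$. Computing $\kappa$ in
this metric gives $\kappa(g)=\frac1{24}Y(g)^2-\frac12\|E_{\tilde g}\|^2$, and
therefore
\begin{equation}\label{yam}
Y(g)^2\geq24\,\kappa(g),\qquad\|E_{\tilde g}\|^2\leq2\big(16\pi^2-\kappa(g)\big).
\end{equation}
For the basic theory of the Ricci flow (existence as long as the curvature is
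bounded, evolution equations, Shi's derivative estimates) and for Cheeger-Gromov
compactness, we refer to \cite{To}.

\subsection{Computation of $16\pi^2-\kappa(g)$}

Let $p\in M$ and $r:=d_g(p,\cdot)$. By {\bf (a)}, there is a positive function $G$
on $M\setminus\{p\}$ with $(-6\Delta+S_g)G=24\pi^2\delta_p$. We define
$$f:=G^{-1},\qquad H:=\nabla^2f-\frac14(\Delta f)g,\qquad Z:=f^{-1}H .$$
Near $p$ we have $f=r^2+O(r^3)$, and this expansion can be differentiated twice
(see \cite[\S6]{LP}). Hence $f\in C^2(M)$, $H=O(r)$, $Z\in L^2$, and
$|\nabla f|^2/f$ tends to $4$ at $p$. Away from $p$,
\begin{equation}\label{eqf}
\Delta f=\frac{2|\nabla f|^2}f-\frac{S_g}6f .
\end{equation}

\begin{lemma}[cf.\ \cite{HR,HY}]
Under {\bf (a)}, for every $p\in M$,
\begin{equation}\label{key}
16\pi^2-\kappa(g)=\frac12\int_M|E_g+2Z|^2dv_g .
\end{equation}
\end{lemma}

\begin{proof}
For $\eta>0$, let $g':=(f+\eta)^{-2}g$. The conformal transformation laws and
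\eqref{eqf} give
$$E_{g'}=E_g+\frac{2H}{f+\eta},\qquad
S_{g'}=\eta\Big(\frac{12|\nabla f|^2}f+S_g(f+\eta)\Big).$$
By approximation, the conformal invariance of
$\int(\frac1{24}S^2-\frac12|E|^2)dv$ holds for $C^2$ conformal factors. Thus
$$\kappa(g)=\frac1{24}\int_M\Big(\frac{12|\nabla f|^2}f+S_g(f+\eta)\Big)^2
\frac{\eta^2\,dv_g}{(f+\eta)^4}-\frac12\int_M\Big|E_g+\frac{2H}{f+\eta}\Big|^2dv_g .$$
As $\eta\to0$, the measures $\eta^2(f+\eta)^{-4}dv_g$ converge to
$\frac{\pi^2}6\delta_p$, so the first term tends to
$\frac1{24}\cdot48^2\cdot\frac{\pi^2}6=16\pi^2$. Dominated convergence applies to
the second one.
\end{proof}

\subsection{Estimate of $E$ along the Ricci flow}

We consider Ricci flows $(g_t)_{t\in[0,T]}$ on $M$ such that, for all $x\in M$ and
$t\in(0,T]$,
\begin{equation}\label{boot}
|\Rm_{g_t}|(x)\leq\frac\al t,\qquad\vol_{g_t}B_{g_t}(x,\sqrt t\,)\geq t^2 .
\end{equation}
Unless otherwise stated, norms and integrals at time $t$ refer to $g_t$, and we
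write $E_t:=E_{g_t}$.

\begin{lemma}\label{flow}
For every sufficiently small universal $\al>0$, if \eqref{boot} holds and
$\|E_0\|\leq\al/8$, then $\|E_t\|\leq4\|E_0\|$ for all $t\in[0,T]$.
\end{lemma}

\begin{proof}
The constants $C$ below do not depend on $\al$. We claim that if $t_1\in(0,T]$ and
$\|E_t\|\leq\al$ on $[0,t_1]$, then
\begin{equation}\label{claim}
\|E_{t_1}\|\leq2\|E_0\|+C\al\sup_{[0,t_1]}\|E_t\| .
\end{equation}
When $C\al\leq\frac12$, this gives $\|E_t\|\leq4\|E_0\|\leq\al/2$ on any interval
$[0,t_1]$ on which $\|E_t\|\leq\al$, and the lemma follows by continuity. Since
\eqref{boot} and \eqref{claim} are invariant under parabolic rescaling, we may take
$t_1=1$.

\smallskip
\noindent{\it Step 1: a local bound on the full curvature.}
By \eqref{boot} and \cite{CGT}, the injectivity radius of $g_1$ is bounded below.
So we can cover $M$ by $g_1$-balls $B_j$ of a small universal radius, such that the
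doubled balls $2B_j$ are uniformly bi-Lipschitz to Euclidean balls and each of them
meets at most $C$ others. Choose cut-off functions $0\leq\varphi_j\leq1$, equal to
$1$ on $B_j$, supported in $2B_j$, and uniformly bounded in $C^2(g_1)$. By
\eqref{boot} and Shi's estimates,
\begin{equation}\label{compare}
t^{C\al}g_1\leq g_t\leq t^{-C\al}g_1,\qquad|\nabla\Rm_{g_t}|\leq Ct^{-3/2}.
\end{equation}
The time derivative of the Levi-Civita connection is bounded by $C|\nabla\Rm|$.
Integrating from $t$ to $1$, we find at time $t$, for $\al$ small,
$$|\nabla^2\varphi_j|\leq Ct^{-1/2-C\al}\leq Ct^{-3/4}.$$

Let $\Pf:=|W|^2+\frac1{24}S^2-\frac12|E|^2$ be the Chern-Gauss-Bonnet integrand. In
dimension four, the first variation of $\Pf\,dv$ in a direction $h$ is a constant
multiple of $\nabla_i\nabla_k(P^{ijkl}h_{jl})\,dv$, where $P$ is the double dual of
the curvature tensor, which is divergence free. Two integrations by parts give
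$$\Big|\frac d{dt}\int_M\varphi_j\Pf\,dv\Big|\leq
C\int_M|\nabla^2\varphi_j|\,|\Rm|^2dv\leq Ct^{-3/4}\mu(t),$$
where $\mu(t):=\max_j\int_{B_j}|\Rm|^2dv_{g_t}$. At time $1$ we have
$|\int\varphi_j\Pf\,dv|\leq C\al^2$. Moreover $|\Rm|^2\leq C(\Pf+|E|^2)$ pointwise,
and $\|E_t\|\leq\al$. It follows that
$$\mu(t)\leq C\al^2+C\int_t^1\tau^{-3/4}\mu(\tau)\,d\tau ,$$
and Gronwall's lemma yields $\mu(t)\leq C\al^2$ on $(0,1]$.

Together with \eqref{boot}, this gives $\|\Rm\|^2_{L^4(B_j)}\leq C\al^2/t$. On each
$B_j$ we apply H\"older's inequality, the Sobolev inequality of $(B_j,g_1)$ and
\eqref{compare}. Summing over $j$, we obtain for every smooth function $\psi$, at
time $t$,
\begin{equation}\label{mult}
\big\|\,|\Rm|\,\psi\big\|\leq C\al\,t^{-1/2-C\al}\big(\|\psi\|+\|\nabla\psi\|\big).
\end{equation}

\smallskip
\noindent{\it Step 2: a duality argument.}
Let $\psi\geq0$ be a smooth solution of $\partial_t\psi=-\Delta\psi$ on
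$M\times[0,1]$ with $\|\psi(1)\|=1$. Then
\begin{equation}\label{back}
-\frac d{dt}\|\psi\|^2=-2\|\nabla\psi\|^2+\int_MS\psi^2dv,\qquad
-\frac d{dt}\|\nabla\psi\|^2\leq\frac{C\al}t\|\nabla\psi\|^2 .
\end{equation}
The first relation shows that $\|\psi(t)\|\leq t^{-C\al}$, and that
$\|\nabla\psi\|\leq C$ at some time in $[\frac12,1]$. The second one then gives
$\|\nabla\psi(t)\|\leq Ct^{-C\al}$ for $t\leq\frac12$. Using \eqref{mult} for
$t\leq\frac12$ and \eqref{boot} for $t\geq\frac12$, we get
$$\big\|\,|\Rm|\,\psi\big\|\leq C\al\,t^{-3/4}\qquad\text{for all }t\in(0,1].$$
Going back to \eqref{back}, we have $-\frac d{dt}\|\psi\|\leq C\al\,t^{-3/4}$. Hence
$\|\psi(0)\|\leq1+C\al\leq2$.

The trace-free Ricci tensor satisfies an equation of the form
$\partial_tE=\Delta E+\Rm*E$, so that $\partial_t|E|\leq\Delta|E|+C|\Rm||E|$ in the
weak sense. Consequently
$$\frac d{dt}\int_M|E|\psi\,dv\leq C\int_M|\Rm||E|\psi\,dv
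\leq C\al\,t^{-3/4}\|E_t\| .$$
Integrating over $[0,1]$ and taking the supremum over $\psi(1)$ proves
\eqref{claim}.
\end{proof}

\subsection{Estimate of $\kappa$ along the Ricci flow}\label{kappaflow}

Suppose that $g$ satisfies {\bf (a)} and that $\delta:=16\pi^2-\kappa(g)$ is small.
Let $g_t$ be the Ricci flow starting at the Yamabe metric $\tilde g$. From
$\partial_tS\geq\Delta S+\frac12S^2$ and the maximum principle,
\begin{equation}\label{Smin}
S_{g_t}\geq\frac{12}{1-6t}.
\end{equation}
The Euclidean unit ball has volume $\pi^2/2>1$, so \eqref{boot} holds for small $t$.
Let $(0,T]$ be the maximal interval on which it holds. By \eqref{Smin} we have
$T\leq C\al$. We now fix $\al$ so that Lemma \ref{flow} applies and
$T\leq\frac1{12}$. The flow continues beyond $T$ because its curvature is bounded.
Therefore
\begin{equation}\label{sat}
\text{at time $T$, one of the inequalities \eqref{boot} is an equality at some
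point $p$.}
\end{equation}

By \eqref{yam} and Lemma \ref{flow}, $\|E_t\|^2\leq32\delta$ on $[0,T]$. Since
$S_{g_t}>0$, Formula \eqref{key} gives $\kappa(g_t)\leq16\pi^2$, and so
$$\|S_{g_t}\|^2=24\kappa(g_t)+12\|E_t\|^2\leq Y_0^2+C\delta .$$
Let $V(t)$ be the volume of $g_t$. As $V'=-\int S\,dv$, we get
$(\sqrt V)'\geq-\frac12(Y_0+C\delta)$. Also $12\sqrt{V(0)}=Y(g)\geq Y_0-C\delta$ by
\eqref{yam}. Hence $12\sqrt{V(T)}\geq(1-6T)Y_0-C\delta$, and \eqref{Smin} shows that
$\|S_{g_T}\|\geq Y_0-C\delta$. We have proved that
\begin{equation}\label{final}
\|E_T\|^2\leq C\delta,\qquad16\pi^2-\kappa(g_T)\leq C\delta .
\end{equation}

\subsection{Conclusion}

If the theorem is false, there are manifolds $(M_i,g_i)$ satisfying {\bf (a)}, none
of them diffeomorphic to $\mS^4$, with $\kappa(g_i)\to16\pi^2$. Apply
\S\ref{kappaflow} to each of them. Let $T_i$ and $p_i$ be the time and the point in
\eqref{sat}, and let $h_i$ be the metric at time $T_i$, divided by $T_i$. By
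\eqref{boot}, Shi's estimates and \cite{CGT}, a subsequence of $(M_i,h_i,p_i)$
converges smoothly to a complete connected pointed manifold $(N,h,p)$. By
\eqref{final} and \eqref{Smin}, $h$ is Einstein, with constant scalar curvature
$S_h\geq0$. By \eqref{sat}, either $|\Rm_h|(p)=\al$ or $\vol B_h(p,1)=1$. In both
cases,
\begin{equation}\label{notflat}
(N,h)\text{ is not isometric to }\mR^4 .
\end{equation}

Let $G_i$ be the Green's function of $h_i$ with pole $p_i$. By \eqref{final} and
\eqref{yam}, $Y(h_i)\geq c$. For $a>0$, we test the equation of $G_i$ against
$w:=\min(G_i,a)$. Since $S_{h_i}>0$,
$$c\,a^2\vol\{G_i>a\}^{1/2}\leq\int_{M_i}\big(6|\nabla w|^2+S_{h_i}w^2\big)dv_{h_i}
\leq24\pi^2a .$$
As $\vol B(p_i,1)\geq1$, it follows that $G_i\leq C$ at some point of
$B(p_i,1)\setminus B(p_i,c)$. By the Harnack inequality and elliptic estimates, a
subsequence of $G_i$ converges smoothly on $N\setminus\{p\}$ to a solution $G\geq0$
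of $(-6\Delta+S_h)G=0$. On a small fixed ball around $p_i$, the maximum principle
bounds the difference between $G_i$ and the Dirichlet Green's function of that ball,
uniformly in $i$. Thus $G\sim r^{-2}$ at $p$, and $G>0$ by the strong maximum
principle.

We now use \eqref{key} for $h_i$ and the pole $p_i$. Together with \eqref{final}, it
shows that the corresponding tensors $Z_i$ tend to $0$ in $L^2$. Hence $f:=G^{-1}$
satisfies $\nabla^2f=\frac14(\Delta f)h$ on $N\setminus\{p\}$. Taking the
divergence, we see that $\Delta f+\frac13S_hf$ is constant. So the bounded
singularity of $f$ at $p$ is removable, and $f\sim r^2$ determines the constant:
$$\nabla^2f=\Big(2-\frac{S_h}{12}f\Big)h\qquad\text{on }N .$$
A complete manifold carrying a solution of $\nabla^2f=2h$ is Euclidean \cite{Ts}, so
\eqref{notflat} excludes $S_h=0$. Therefore $S_h>0$, and $\phi:=f-24/S_h$ is a
nonconstant solution of $\nabla^2\phi=-\frac{S_h}{12}\phi\,h$. By Obata's theorem
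\cite{Ob}, $(N,h)$ is a round sphere. Since $N$ is compact, $M_i$ is diffeomorphic
to $N$ for large $i$, a contradiction. The last assertion of Theorem \ref{main}
follows from \eqref{cgb}. \qed

\section{Proof of Theorem \ref{einstein}}

We set $\theta:=\vol(M,g)/\vol(\mS^4)\leq1$ and assume, for a contradiction, that
$\theta\geq\frac{15}{16}$. By Bishop's inequality on the universal cover, $M$ is
simply connected. As $(M,g)$ is not the round sphere, $W_g\not\equiv0$, and we
orient $M$ so that $W^+\not\equiv0$. Let $\lambda_1,\lambda_2,\lambda_3$ be the
eigenvalues of $W^+$ on self-dual two-forms. They satisfy $\sum\lambda_a=0$ and
$\sum\lambda_a^2=|W^+|^2$. We put
$$\lambda:=\sqrt{\tfrac23}\,|W^+|,\qquad\Lambda:=\max_M\lambda,\qquad
u:=(\lambda/\Lambda)^{1/3}\in[0,1].$$
Then $\lambda_a\leq\lambda$ and $\lambda_1\lambda_2\lambda_3\leq\lambda^3/4$.

{\it We choose the pole $p$ so that $u(p)=1$}, and keep the notation $G,f,H,Z$ of
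Section \ref{proof1}. Here $(-\Delta+2)G=4\pi^2\delta_p$, and \eqref{key} becomes
\begin{equation}\label{keyE}
\int_M|Z|^2dv_g=8\pi^2(1-\theta).
\end{equation}
We shall bound the left-hand side from below.

We first need a gradient estimate, which is the analogue of Colding's \cite{Co}. Let
$F:=|\nabla f|^2/f+f$. Equation \eqref{eqf} reads $\Delta f=2F-4f$, and one computes
$$\nabla F=2f^{-1}H(\nabla f),\qquad
\diver H=\tfrac34\nabla\Delta f+3\nabla f=3f^{-1}H(\nabla f).$$
Hence $\diver(f^{-2}\nabla F)=2f^{-3}|H|^2\geq0$ away from $p$. Since $F$ tends to
$4$ at $p$, the maximum principle gives $F\leq4$, that is
\begin{equation}\label{grad}
|\nabla f|^2\leq f(4-f).
\end{equation}

\subsection{Estimate of $Z$ in terms of $W^+$}

For $s\geq0$, define
$$z(s):=\frac s{s+2},\qquad
\omega(s):=2z-\frac{z(1+z)^2}{2+z}=\frac2{2+z}-(1-z)^2\geq0 .$$

\begin{lemma}\label{weyl}
With $q:=|\nabla f|^2/f^2$, we have
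$$\int_M|Z|^2dv_g\geq\frac{3\Lambda}8\int_M\omega(\Lambda f)\,u^6q\,dv_g .$$
\end{lemma}

\begin{proof}
We compute in an orthonormal frame. Our sign convention is that $R_{1212}$ is a
sectional curvature, so that $\nabla_if_{jl}-\nabla_jf_{il}=R_{ijlm}f_m$. For
symmetric tensors $A$ and $B$, let $W^+(A,B):=W^+_{ijkl}A_{ik}B_{jl}$. Consider the
vector field
$$X_i:=W^+_{ijkl}f_kf_{jl}=W^+_{ijkl}f_kH_{jl}.$$
Since $g$ is Einstein, $W^+$ is divergence free. Moreover
$W^+_{ijkl}R_{ijml}=W^+_{ijkl}W^+_{ijml}=|W^+|^2g_{km}$. Therefore
$$\diver X=W^+(H,H)+\tfrac12W^+_{ijkl}R_{ijlm}f_kf_m
=W^+(H,H)-\tfrac12|W^+|^2|\nabla f|^2 .$$
Write $z=z(\Lambda f)$ and $\psi:=z/(\Lambda f^2)$, so that
$\nabla\psi=-(1+z)\psi\nabla f/f$. The field $\psi X$ is bounded near $p$, so its
divergence has zero integral. This gives $\int_M|Z|^2dv_g=\int_MJ\,dv_g$, where
$$J:=|Z|^2-\frac z\Lambda W^+(Z,Z)+\frac{z(1+z)}\Lambda\,q\,W^+(\nu\otimes\nu,Z)
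+\frac z{2\Lambda}|W^+|^2q$$
and $\nu$ is a unit vector with $\nabla f=|\nabla f|\nu$.

We minimize $J$ with respect to $Z$ at each point. The space of trace-free symmetric
tensors is the tensor product of the spaces of self-dual and anti-self-dual forms,
and $W^+$ acts on the first factor. It is thus the orthogonal sum of three
three-dimensional subspaces, on which $W^+$ acts by $\lambda_1$, $\lambda_2$ and
$\lambda_3$. The projection of $\nu\otimes\nu$ on each of them has norm $\frac12$.
Put $x_a:=z\lambda_a/\Lambda$ and $y:=z\lambda/\Lambda$, so that $x_a\leq y\leq z<1$.
Completing the squares,
$$J\geq\frac z{2\Lambda}|W^+|^2q-\frac{(1+z)^2q^2}{16}\sum_a\frac{x_a^2}{1-x_a}.$$
We have $\sum x_a=0$, $\sum x_a^2=\frac32y^2$ and $e:=x_1x_2x_3\leq y^3/4$. Hence
$$\sum_a\frac{x_a^2}{1-x_a}=\frac{3-\frac34y^2}{1-\frac34y^2-e}-3
\leq\frac{3y^2}{(1-y)(2+y)}\leq\frac{2z^2|W^+|^2}{\Lambda^2(1-z)(2+z)}.$$
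Finally, \eqref{grad} gives $q\leq4/f=2\Lambda(1-z)/z$. We conclude that
$J\geq\frac1{4\Lambda}\,\omega(\Lambda f)|W^+|^2q$, and it remains to substitute
$|W^+|^2=\frac32\Lambda^2u^6$.
\end{proof}

\subsection{Estimate of the flux of $G$}

For $t>0$, let
$$A(t):=\int_M\Big(G-\frac1t\Big)_+dv_g,\qquad
\Phi(t):=4\pi^2-2\int_{\{f<t\}}G\,dv_g\geq0 .$$
At regular values of $f$ we have $\Phi(t)=\int_{\{f=t\}}|\nabla G|$. By Fubini's
theorem,
\begin{equation}\label{fubini}
\int_0^t\Phi(\tau)\,d\tau=4\pi^2t-2tA(t).
\end{equation}
A subscript $0$ will denote the same objects on $\mS^4$. There $f_0=2(1-\cos r)$,
and one finds $\Phi_0(t)=4\pi^2(1-t/4)_+^2$ and
$0\leq A_0'(t)=t^{-2}\vol\{f_0<t\}\leq\pi^2/2$.

\begin{lemma}\label{flux}
For all $t>0$, we have $A(t)\leq\frac{8\pi^2}{15}t$ and
$\Phi(t)\geq4\pi^2\big(1-\frac35t\big)$.
\end{lemma}

\begin{proof}
We use Talenti's symmetrization argument \cite{Ta}. Let $I(y)$ be the area of the
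boundary of a cap of volume $y$ in $\mS^4$. By the L\'evy-Gromov inequality
\cite[Appendix C]{Gr}, the boundary of a domain of volume $\theta y$ in $M$ has area
at least $\theta I(y)$. The level sets of $G$ have zero volume because $\Delta G>0$.
For $0<y<\vol(\mS^4)$ we can thus define $a(y)$ by $\vol\{G>a(y)\}=\theta y$. Let
$U(y):=\int_{\{G>a(y)\}}G\,dv_g$, so that $U'=\theta a$. For almost every $a$, the
Cauchy-Schwarz inequality and the coarea formula give
$$\theta^2I(y)^2\leq\int_{\{G=a\}}|\nabla G|\int_{\{G=a\}}|\nabla G|^{-1}
\leq-\theta\,\frac{dy}{da}\,(4\pi^2-2U).$$
So $a(y)$ is locally Lipschitz and $-I^2U''\leq4\pi^2-2U$, with equality for $U_0$.
Thus $U-U_0$ is convex wherever it is positive. It vanishes at both endpoints, where
$U$ and $U_0$ take the values $0$ and $2\pi^2$. Hence $U\leq U_0$. Since
$1/\theta\leq16/15$,
\begin{equation}\label{AA0}
A(t)=\sup_y\Big(U(y)-\frac{\theta y}t\Big)\leq A_0\Big(\frac t\theta\Big)
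\leq A_0(t)+\frac{\pi^2t}{30}\leq\frac{8\pi^2t}{15}.
\end{equation}

For the second inequality we may assume that $t\leq\frac53$. By the coarea formula
and \eqref{grad}, for almost every $\tau\in(0,4)$,
$$-\Phi'(\tau)\geq\frac2\tau\int_{\{f=\tau\}}|\nabla f|^{-1}
\geq\frac{2\Phi(\tau)}{4-\tau}.$$
As $\Phi$ is monotone, it follows that $\rho:=\Phi/\Phi_0$ is nonincreasing on
$(0,4)$, with $\rho\leq1$. Using the convexity of $\Phi_0$, then \eqref{fubini} and
\eqref{AA0}, we get
$$4\pi^2\big(1-\rho(t)\big)\,t\Big(1-\frac{3t}8\Big)^2
\leq\int_0^{2t}(\Phi_0-\Phi)\,d\tau=4t\,(A-A_0)(2t)\leq\frac{4\pi^2t^2}{15}.$$
Therefore
$$\frac{\Phi(t)}{4\pi^2}=\rho(t)\Big(1-\frac t4\Big)^2\geq1-\frac{3t}5
+t\Big[\frac1{10}+\frac t{16}-\frac1{15}\Big(\frac{8-2t}{8-3t}\Big)^2\Big].$$
The bracket is concave on $[0,\frac53]$. Its values at the endpoints are
$\frac1{30}$ and $\frac{49}{240}-\frac{196}{1215}$, which are both positive.
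\end{proof}

\subsection{Estimate of $W^+$ on the level sets of $G$}

For our Einstein metric, Derdzi\'nski's formula \cite{De} and the refined Kato
inequality of Gursky and LeBrun \cite{GL} read
$$\Delta|W^+|^2=2|\nabla W^+|^2+12|W^+|^2-36\lambda_1\lambda_2\lambda_3,\qquad
|\nabla W^+|^2\geq\frac53\big|\nabla|W^+|\big|^2 .$$
As in \cite{GL}, they imply that for $\eta>0$,
$$\Delta(|W^+|^2+\eta)^{1/6}\geq(2-\lambda)\,|W^+|^2\,(|W^+|^2+\eta)^{-5/6}.$$
Evaluating at $p$, we find $\Lambda\geq2$. Letting $\eta\to0$, we find
$\Delta u\geq(2-\lambda)u$, and hence $(-\Delta+2)(1-u)\geq2-\Lambda$. We apply
Green's formula to $1-u$ and $G-1/t$ on $\{f<t\}$, where $t$ is a regular value.
This is justified by performing it before passing to the limit in $\eta$. Since
$u(p)=1$, we obtain
$$\int_{\{f=t\}}(1-u)|\nabla G|+\frac2t\int_{\{f<t\}}(1-u)\,dv_g
\leq(\Lambda-2)A(t).$$
Set $\sigma:=\frac2{15}\Lambda t$ and assume that $\sigma\leq1$. The function $u^6$
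lies above its tangent at $1-\sigma$, that is
$$u^6\geq(1-\sigma)^5\big(1+5\sigma-6(1-u)\big).$$
The last two inequalities and Lemma \ref{flux} lead to
\begin{align}
\frac1{4\pi^2}\int_{\{f=t\}}u^6|\nabla G|
&\geq(1-\sigma)^5\Big[(1+5\sigma)\Big(1-\frac{3t}5\Big)-6\sigma+\frac{8t}5\Big]\notag\\
&=(1-\sigma)^6+t\,(1-\sigma)^5(1-3\sigma).\label{mean}
\end{align}
All of this remains valid when the level set is empty.

\subsection{Conclusion}

By \eqref{keyE}, Lemma \ref{weyl} and the coarea formula,
$$8\pi^2(1-\theta)\geq\frac{3\Lambda}8\int_0^{15/(2\Lambda)}\omega(\Lambda t)
\Big(\int_{\{f=t\}}u^6|\nabla G|\Big)dt .$$
We insert \eqref{mean} and take $s=\Lambda t$ as variable, so that $\sigma=2s/15$.
This gives
\begin{equation}\label{last}
1-\theta\geq\frac3{16}\Big({\bf I}+\frac1\Lambda\,{\bf II}\Big),
\end{equation}
where
$${\bf I}:=\int_0^{15/2}\omega(s)(1-\sigma)^6ds,\qquad
{\bf II}:=\int_0^{15/2}s\,\omega(s)(1-\sigma)^5(1-3\sigma)\,ds .$$
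For $s\leq\frac{15}2$ we have $z<\frac45$. On $[0,\frac45]$ the function
$z\mapsto\frac2{2+z}-(1-z)^2$ is concave and increasing. Since $z(s)$ has the same
two properties, $\omega$ is concave and increasing on $[0,\frac{15}2]$, with
$\omega(0)=0$.

In particular $\omega(s)/s$ is nonincreasing. The function
$\sigma^2(1-\sigma)^5(1-3\sigma)$ has zero integral on $[0,1]$, and it changes sign
once, from positive to negative. Hence ${\bf II}\geq0$.

Next, we claim that on $[0,\frac{15}2]$,
$$\omega(s)\geq\tfrac14\min(s,\tfrac12)+\tfrac3{20}\min(s,1)+\tfrac3{40}\min(s,2)
+\tfrac3{50}\min(s,3).$$
By concavity and monotonicity, it suffices to check this at $s=\frac12,1,2,3$. At
these points $\omega$ equals $\frac{74}{275},\frac{26}{63},\frac{11}{20},\frac{198}{325}$,
while the right-hand side takes the smaller values $0.2675$, $0.41$, $0.545$,
$0.605$. Furthermore,
$$\int_0^{15/2}\min(s,b)\Big(1-\frac{2s}{15}\Big)^6ds
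=\frac{225}{224}\Big[1-\Big(1-\frac{2b}{15}\Big)^8\Big].$$
For $b=\frac12,1,2,3$, the bracket exceeds $0.424$, $0.681$, $0.916$, $0.983$
respectively. Therefore
$${\bf I}>\tfrac14(0.424)+\tfrac3{20}(0.681)+\tfrac3{40}(0.916)+\tfrac3{50}(0.983)
>0.335>\tfrac13 .$$
Now \eqref{last} gives $1-\theta>\frac1{16}$, contrary to our assumption. This
proves Theorem \ref{einstein}. \qed

\begin{remark}
We do not claim that the constant $15/16$ is optimal. The Fubini-Study metric on
$\mathbb{C}P^2$ has $\theta=3/4$ and $\kappa=12\pi^2$. So the best constant in
Theorem \ref{einstein} lies between $3/4$ and $15/16$, and one must have
$\ep\leq4\pi^2$ in Theorem \ref{main}. The sharp values are not determined here.
Assumption {\bf (a)} cannot be removed, since a compact oriented hyperbolic
four-manifold has $\kappa=8\pi^2\chi\geq16\pi^2$.
\end{remark}

\begin{thebibliography}{CQY07b}

\bibitem[An90]{An90} M. T. Anderson, {\it Convergence and rigidity of manifolds under
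Ricci curvature bounds}, Invent. Math. {\bf 102} (1990).

\bibitem[CCL22]{CCL} P.-Y. Chan, E. Chen and M.-C. Lee, {\it Small curvature
concentration and Ricci flow smoothing}, J. Funct. Anal. {\bf 282} (2022).

\bibitem[CGY03]{CGY} S.-Y. A. Chang, M. J. Gursky and P. C. Yang, {\it A conformally
invariant sphere theorem in four dimensions}, Publ. Math. IH\'ES {\bf 98} (2003).

\bibitem[CQY07a]{CQY07a} S.-Y. A. Chang, J. Qing and P. Yang, {\it On a conformal gap
and finiteness theorem for a class of four-manifolds}, Geom. Funct. Anal. {\bf 17}
(2007), arXiv:math/0508621.

\bibitem[CQY07b]{CQY07b} S.-Y. A. Chang, J. Qing and P. Yang, {\it Some progress in
conformal geometry}, SIGMA {\bf 3} (2007), arXiv:0712.2794.

\bibitem[CGT82]{CGT} J. Cheeger, M. Gromov and M. Taylor, {\it Finite propagation
speed, kernel estimates for functions of the Laplace operator, and the geometry of
complete Riemannian manifolds}, J. Differential Geom. {\bf 17} (1982).

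\bibitem[CT06]{CT} J. Cheeger and G. Tian, {\it Curvature and injectivity radius
estimates for Einstein 4-manifolds}, J. Amer. Math. Soc. {\bf 19} (2006).

\bibitem[Co12]{Co} T. H. Colding, {\it New monotonicity formulas for Ricci curvature
and applications. I}, Acta Math. {\bf 209} (2012).

\bibitem[De83]{De} A. Derdzi\'nski, {\it Self-dual K\"ahler manifolds and Einstein
manifolds of dimension four}, Compositio Math. {\bf 49} (1983).

\bibitem[Gr99]{Gr} M. Gromov, {\it Metric structures for Riemannian and
non-Riemannian spaces}, Birkh\"auser, 1999.

\bibitem[Gu99]{Gu99} M. J. Gursky, {\it The principal eigenvalue of a conformally
invariant differential operator, with an application to semilinear elliptic PDE},
Comm. Math. Phys. {\bf 207} (1999).

\bibitem[Gu00]{Gu00} M. J. Gursky, {\it Four-manifolds with $\delta W^+=0$ and
Einstein constants of the sphere}, Math. Ann. {\bf 318} (2000).

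\bibitem[GL99]{GL} M. J. Gursky and C. LeBrun, {\it On Einstein manifolds of positive
sectional curvature}, Ann. Global Anal. Geom. {\bf 17} (1999).

\bibitem[GM26]{GM} M. J. Gursky and A. Malchiodi, {\it Einstein four-manifolds of
positive sectional curvature and ADM mass}, arXiv:2609.30803.

\bibitem[HY15]{HY} F. Hang and P. C. Yang, {\it Sign of Green's function of Paneitz
operators and the $Q$ curvature}, Int. Math. Res. Not. (2015).

\bibitem[HR09]{HR} E. Humbert and S. Raulot, {\it Positive mass theorem for the
Paneitz-Branson operator}, Calc. Var. Partial Differential Equations {\bf 36} (2009).

\bibitem[La26]{La} M. Lai, {\it Normalized Weyl energy and the differential topology
of four-manifolds}, arXiv:2611.30761.

\bibitem[LP87]{LP} J. M. Lee and T. H. Parker, {\it The Yamabe problem}, Bull. Amer.
Math. Soc. {\bf 17} (1987).

\bibitem[LL25]{LL} M.-C. Lee and T.-K. Lee, {\it Local mollification of metrics with
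small curvature concentration}, arXiv:2510.12673.

\bibitem[Ob62]{Ob} M. Obata, {\it Certain conditions for a Riemannian manifold to be
isometric with a sphere}, J. Math. Soc. Japan {\bf 14} (1962).

\bibitem[Tal76]{Ta} G. Talenti, {\it Elliptic equations and rearrangements}, Ann.
Scuola Norm. Sup. Pisa {\bf 3} (1976).

\bibitem[Tas65]{Ts} Y. Tashiro, {\it Complete Riemannian manifolds and some vector
fields}, Trans. Amer. Math. Soc. {\bf 117} (1965).

\bibitem[To06]{To} P. Topping, {\it Lectures on the Ricci flow}, Cambridge University
Press, 2006.

\end{thebibliography}

\end{document}
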